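\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Reg}{\mathcal{R}^*}
\newcommand{\en}{\mathsf{e}}
\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

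\begin{document}
\title{Remainder estimates in Weyl's law\\ on collapsed $\RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Weyl's law with a power-saving remainder on every compact $\RCD(K,N)$ space whose essential dimension $n$ satisfies $(n-1)(N-n-4)<4$. The remainder is $O(\lambda^{b/2})$ for all $b>\frac12\bigl(n-1+\sqrt{(n-1)(N-1)}\bigr)$, with a constant that does not depend on the measure. This exponent is optimal in a range which includes all the cases with $N\ge n+4$.
\end{abstract}

\tableofcontents

\section{Introduction}

On a closed Riemannian manifold $M$ of dimension $n$, the number of eigenvalues of the Laplacian not exceeding $\lambda$ is
\[
c_n\Ha^n(M)\lambda^{n/2}+O(\lambda^{(n-1)/2}),\qquad c_n:=\frac{\omega_n}{(2\pi)^n},
\]
where $\omega_n$ is the volume of the Euclidean unit ball. The first term is Weyl's law. The remainder estimate is due to Avakumovi\'c, Levitan and H\"ormander (see \cite{Ho}), and it is attained on the sphere. Singularities can make the remainder larger. For Euclidean domains with fractal boundary, for instance, it is controlled by the Minkowski dimension of the boundary \cite{La}.

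Now let $(X,\dist,\meas)$ be a compact $\RCD(K,N)$ space of essential dimension $n$, with counting function $N_X(\lambda)$ and reduced regular set $\Reg$. Ambrosio, Honda and Tewodrose \cite[Theorem 4.3]{AHT} proved that
\begin{equation}\label{eq:AHTlaw}
\lim_{\lambda\to\infty}\lambda^{-n/2}N_X(\lambda)=c_n\Ha^n(\Reg)<\infty
\end{equation}
holds if and only if
\begin{equation}\label{eq:AHTcrit}
\lim_{r\to0}\int_X\frac{r^n}{\meas(B_r(x))}\di\meas=\int_X\lim_{r\to0}\frac{r^n}{\meas(B_r(x))}\di\meas<\infty .
\end{equation}
Related results are in \cite{Di,ZZ}. The criterion is satisfied if $n=N$, if $\meas$ is Ahlfors regular, or if $n=1$ \cite{IKY}. It can also fail. Building on \cite{PW}, Dai, Honda, Pan and Wei \cite{DHPW} found an $\RCD(-1,10)$ space with $n=2$ for which $N_X(\lambda)$ grows like $\lambda\log\lambda$. None of these works gives a rate of convergence in \eqref{eq:AHTlaw}, and we are not aware of a general remainder estimate for collapsed spaces.

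In order to state our result, set
\begin{equation}\label{eq:beta}
\beta=\beta(n,N):=\frac{n-1+\sqrt{(n-1)(N-1)}}{2}.
\end{equation}
Then $\beta\ge n-1$, and $\beta<n$ exactly when $(n-1)(N-n-4)<4$. Under this sole assumption we prove (Theorem~\ref{thm:main}) that $\Ha^n(X)=\Ha^n(\Reg)<\infty$ and that, for every $b>\beta$,
\begin{equation}\label{eq:intro}
\bigl|N_X(\lambda)-c_n\Ha^n(X)\lambda^{n/2}\bigr|\le C(K,N,D,b)\,\lambda^{b/2}\qquad\forall\lambda\ge1,
\end{equation}
where $D$ is an upper bound for the diameter. The assumption holds whenever $N\le n+4$ or $N<9$. In particular, \eqref{eq:intro} applies to every nontrivial compact Ricci limit of manifolds of dimension at most eight. The example of \cite{DHPW} has $\beta=n=2$.

The exponent $\beta$ cannot be lowered (Corollary~\ref{cor:sharp}) when $n\ge2$ and
\begin{equation}\label{eq:Nstar}
N\ge N_*(n):=\tfrac12\Bigl(n+5+\sqrt{(n-1)(n+7)}\Bigr).
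\end{equation}
Note that $N_*(n)<n+4$. For instance, if $n=2$ the optimal exponent of $\lambda$ in the remainder is $(1+\sqrt{N-1})/4$ for all $5\le N<10$. Two points are left open. We do not reach the endpoint $b=\beta$. Moreover, for $n<N<N_*(n)$ the estimate \eqref{eq:intro} holds but we do not know the optimal exponent.

The proof has a geometric part and a spectral part. The geometric part (Theorem~\ref{thm:cover}) says that the points at which $X$ does not look Euclidean at scale $r$ can be covered by $Cr^{-b}$ balls of radius $r$. It rests on an induction on the dimension and on a Riccati inequality along geodesics. We derive the latter from Han's Bochner inequality \cite{Han1}, the entropic interpolations of Gigli and Tamanini \cite{GT}, and Ren's identity for the density of $\meas$ \cite{Ren}. For spaces of cohomogeneity one, a related inequality between $N$ and the dimension of an orbit was obtained by Navarro, Pan and Zhu \cite{NPZ}.

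The spectral part (Theorem~\ref{thm:berry}) holds for all $N$ and turns any such covering estimate into a remainder estimate. It combines a sum rule in the spirit of Harrell and Stubbe \cite{HS} with a Hilbert--Schmidt bound for commutators with the spectral projection. For Schr\"odinger operators, bounds of this kind appear in \cite{FM,CL}. We obtain ours from a Morawetz estimate (compare \cite{PV}) and from P.~Li's method for bounding dimensions \cite{Li}.

Section 2 collects the facts about $\RCD$ spaces that we use. Section 3 contains the covering estimate. In Section 4 we prove Weyl's law with remainder and construct the examples. The Riccati inequality is proved in the Appendix.

\section{Notation and preliminaries about $\RCD(K,N)$ spaces}

All spaces have full support, $1<N<\infty$, and $V_r(x):=\meas(B_r(x))$. The essential dimension $n$ is the integer such that $\R^n$ is the unique tangent cone at $\meas$-a.e.\ point \cite{BS}; a single point has dimension $0$. It equals the rank of the tangent module, and it is lower semicontinuous under pointed measured Gromov--Hausdorff (pmGH) convergence \cite{Ki}. The set $\Reg$ consists of the $n$-regular points at which
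\[
\theta(x):=\lim_{r\to0}\frac{V_r(x)}{\omega_nr^n}
\]
exists in $(0,\infty)$. By \cite[Theorem 4.1]{AHT}, $\meas=\theta\,\Ha^n|_{\Reg}$. Since $\beta$ is continuous in $N$ and we only consider $b>\beta$, we may increase $N$ slightly and assume $N>n$.

Unless otherwise stated, constants $c,C$ depend only on $K$, $N$ and the parameters in play. A \emph{dyadic} number is one of $1,\frac12,\frac14,\dots$, and $\Cov(A,r)$ is the least number of open balls of radius $r$ that cover $A$.

We use freely the following standard tools:
\begin{itemize}
\item the doubling, Poincar\'e and measure contraction properties;
\item the Bakry--\'Emery estimate, and the Gaussian bounds for the heat kernel and its gradient \cite{JLZ};
\item the gradient estimate for harmonic functions \cite{Ji} and their stability under pmGH convergence \cite{AH};
\item cut-off functions with $r|\nabla\chi|+r^2|\Delta\chi|\le C$ \cite{MN};
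\item the second order calculus of \cite{Gi2}.
\end{itemize}
In particular, for $r\le1$,
\begin{equation}\label{eq:hess}
\int_{B_r(x)}|\Hess u|^2\di\meas\le C\int_{B_{2r}(x)}\bigl((\Delta u)^2+r^{-2}|\nabla u|^2\bigr)\di\meas .
\end{equation}
If $u=(u_a)$ has Lipschitz components in the domain of $\Delta$, the Gram matrix $\Gamma(u):=(\langle\nabla u_a,\nabla u_c\rangle)_{a,c}$ is Sobolev, and $|\nabla\Gamma(u)|\le 2|\nabla u||\Hess u|$.

\begin{definition}[Non-flat set]
Fix a distance $\mathbb D$ inducing pmGH convergence, and put $X_{x,r}:=(X,r^{-1}\dist,\meas/V_r(x),x)$. For $r\le1$ we set
\[
S(r)=S_\eps(r):=\bigl\{x\in X:\ \mathbb D\bigl(X_{x,r},(\R^n,|\cdot|,\Ha^n/\omega_n,0)\bigr)\ge\eps\bigr\}.
\]
\end{definition}

Flatness is equivalent to the existence of almost splitting maps, in the following sense (see \cite{BPS}). In (b) the complementary factor is a point by the semicontinuity of the essential dimension.

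\begin{proposition}[Charts]\label{prop:charts}
Let $X$ have essential dimension $n$.
\begin{itemize}
\item[(a)] Given $\delta>0$, if $\eps$ is small and $z\notin S_\eps(r)$, there is a harmonic map $u:B_{10r}(z)\to\R^n$ with $u(z)=0$, $|\nabla u|\le C$ and $\fint_{B_{10r}(z)}|\Gamma(u)-I|\di\meas\le\delta$. We call $u$ a chart at $(z,r)$.
\item[(b)] Given $\eps>0$, there are $\delta>0$ and a power of two $L\ge2$ with the following property. If $r\le\delta$ and some harmonic map $u:B_{Lr}(x)\to\R^n$ satisfies $\fint_{B_{Lr}(x)}|\Gamma(u)-I|\di\meas\le\delta$, then $x\notin S_\eps(r)$.
\end{itemize}
\end{proposition}

\begin{lemma}\label{lem:density}
If $\eps$ is small and $z\notin S_\eps(r)$, then
\[
\meas\bigl(\{x\in B_r(z):\ \theta(x)\le Cr^{-n}V_r(z)\}\bigr)\ge V_r(z)/C .
\]
\end{lemma}
\begin{proof}
Normalize so that $r=V_r(z)=1$. Let $u$ be a chart and $\Gamma=\Gamma(u)$. Let $\chi$ be a Lipschitz cut-off between $B_{1/2}(z)$ and $B_1(z)$. Let $\zeta$ be a smooth cut-off on symmetric matrices, equal to $1$ near $I$ and supported in $\{|\Gamma-I|<1/2\}$. The measure $\sigma:=\chi\zeta(\Gamma)\meas$ has mass at least $c$. For $\varphi\in C^1_c(\R^n)$,
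\[
\int\partial_a\varphi\di u_\sharp\sigma=\sum_j\int\chi\zeta(\Gamma)(\Gamma^{-1})_{aj}\langle\nabla(\varphi\circ u),\nabla u_j\rangle\di\meas .
\]
Integrating by parts and using \eqref{eq:hess}, we bound this by $C\sup|\varphi|$. So $u_\sharp\sigma$ has a density which is bounded in $BV$, hence in $L^{n/(n-1)}$. Since $u$ is $C$-Lipschitz on $B_1(z)$, we get $\sigma(E)\le C\Ha^n(E)^{1/n}$ for all Borel sets $E\subset B_1(z)$. The set $E=B_1(z)\cap\Reg\cap\{\theta>\Lambda\}$ has $\Ha^n(E)\le1/\Lambda$. Thus for large $\Lambda$ it carries less than half of $\sigma$.
\end{proof}

Finally, let $K=0$ and $p\in X$. A \emph{ray} is a maximal unit speed minimizing geodesic $\gamma$ issuing from $p$; we denote its length by $T_\gamma\in(0,\infty]$. Geodesics do not branch \cite{De}, and the localization theorem \cite[Section 3]{CM} gives a probability measure $q$ on rays such that
\begin{equation}\label{eq:rays}
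\int f\di\meas=\iint_0^{T_\gamma}f(\gamma(s))h_\gamma(s)\di s\di q(\gamma),
\end{equation}
with $h_\gamma^{1/(N-1)}$ positive and concave on $(0,T_\gamma)$. The corresponding density of $\Ha^n|_{\Reg}$ is $J_\gamma:=h_\gamma/(\theta\circ\gamma)$. The next estimate, proved in the Appendix, is the source of the exponent $\beta$.

\begin{proposition}[Growth of the Jacobian]\label{prop:jac}
Let $K=0$ and $2\le n<N$. For $q$-a.e.\ ray with $\frac23\le T_\gamma\le2$, the function $J_\gamma$ has a continuous representative, and
\[
J_\gamma(s)\le C(T_\gamma-s)^{n-1-\beta}J_\gamma(s')\qquad\text{for }\tfrac14\le s'\le\tfrac12,\quad\tfrac23\le s<T_\gamma .
\]
\end{proposition}

\section{Covering estimates for the non-flat set}

We first study a point which stays flat over a range of scales. The following lemma is a simple form of the transformation theorem of \cite{CJN}, and we prove it by the usual three circles argument.

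\begin{lemma}\label{lem:chain}
Let $0<\kappa<1$ and let $\eps$ be small depending on $\kappa$. Let $\rho\le r$ be dyadic, and assume that $x\notin S(t)$ for all dyadic $t\in[\rho,r]$. Then
\begin{equation}\label{eq:vol}
V_r(x)\le(r/\rho)^{n+\kappa}V_\rho(x).
\end{equation}
If moreover $x\in B_r(z)$ and $u$ is a chart at $(z,r)$, then
\begin{equation}\label{eq:gram}
\fint_{B_\rho(x)}\Gamma(u)\di\meas\ge\tfrac12(\rho/r)^\kappa I .
\end{equation}
\end{lemma}
\begin{proof}
Flatness gives $V_t(x)\le2^{n+\kappa}V_{t/2}(x)$, whence \eqref{eq:vol}.

For a harmonic function $v$ put $E(t):=\fint_{B_t(x)}|\nabla v|^2\di\meas$. We claim that if $x\notin S(t)$ and $E(t)\le2^\kappa E(t/2)$, then $E(t/2)\le2^\kappa E(t/4)$. Otherwise, letting $\eps\to0$, we find a harmonic function on the Euclidean unit ball with $E(1)\le2^\kappa$, $E(\frac12)=1$ and $E(\frac14)\le2^{-\kappa}$. For this function $E(t)=\sum_{j\ge0}a_jt^{2j}$ with $a_j\ge0$. Equality holds in the Cauchy--Schwarz inequality $E(\frac12)^2\le E(1)E(\frac14)$. So only one term is present and $4^j=2^\kappa$, which is impossible.

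Apply the claim to $v=\xi\cdot u$ with $|\xi|=1$. Both $E(r)$ and $E(r/2)$ are close to $1$, so \eqref{eq:gram} follows by induction.
\end{proof}

\begin{lemma}\label{lem:exit}
Let $\eps$ be small and let $\rho<r$ be dyadic. Let $A$ be the set of all $x\in B_r(z)\cap S(\rho)$ such that $x\notin S(t)$ for all dyadic $t\in(\rho,r)$. Then $\Cov(A,\rho)\le C(r/\rho)^{n-1}$.
\end{lemma}
\begin{proof}
Take $\kappa=1/3$, and take $L,\delta$ from Proposition~\ref{prop:charts}(b). We may assume that $\rho\le\delta$ and $4L\rho\le r$, since otherwise $r/\rho\le C$. It suffices to treat $A\cap B_{r/2}(z')$ with $z'\in A$. Let $u$ be a chart at $(z',r/2)$, and let $x$ belong to this set.

By \eqref{eq:gram}, the mean $\bar\Gamma$ of $\Gamma(u)$ on $B_{L\rho}(x)$ is at least $c(\rho/r)^\kappa I$. Since $x\in S(\rho)$, the map $\bar\Gamma^{-1/2}u$ violates the hypothesis of Proposition~\ref{prop:charts}(b). Hence $\fint_{B_{L\rho}(x)}|\Gamma(u)-\bar\Gamma|\di\meas\ge c(\rho/r)^\kappa$. The Poincar\'e inequality and \eqref{eq:vol} then give
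\[
\int_{B_{2L\rho}(x)}|\Hess u|^2\di\meas\ge c\rho^{-2}(\rho/r)^{n+3\kappa}V_r(z').
\]
By \eqref{eq:hess}, the sum of these integrals over a $\rho$-separated set of points $x$ is at most $Cr^{-2}V_r(z')$.
\end{proof}

Next we count the balls which are not collapsed and which no long geodesic crosses.

\begin{proposition}\label{prop:ends}
Let $K=0$ and $2\le n<N$, let $A\subset X$ be bounded, and let $L\ge1$ and $\rho\le1$. Let $z_1,\dots,z_M\in A$ be $\rho$-separated points such that, for each $i$,
\begin{itemize}
\item[(i)] no point of $B_\rho(z_i)$ is the midpoint of a minimizing geodesic of length $2L\rho$;
\item[(ii)] the set $G_i:=\{x\in B_\rho(z_i):\theta(x)\le L\rho^{-n}V_\rho(z_i)\}$ has measure at least $V_\rho(z_i)/L$.
\end{itemize}
Then $M\le C(X,A,L)\rho^{-\beta}$.
\end{proposition}
\begin{proof}
In this proof constants may depend on $X$, $A$ and $L$. By compactness of $\bar A$ and rescaling, we may assume that $A\subset B_{1/10}(o)$, that $\dist(o,o')=1$ for some $o'\in X$, and that $L\rho\le1/10$. The measure $\mu:=\sum_iV_\rho(z_i)^{-1}\meas|_{G_i}$ satisfies
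\begin{equation}\label{eq:mu}
M/L\le\mu(X)\le M,\qquad\mu\le C\rho^{-n}\theta^{-1}\meas .
\end{equation}
Let $p\in B_{1/10}(o')$ and consider the rays from $p$. If $\gamma(s)\in\bigcup G_i$, then $\frac23\le s\le\frac32$, and $T_\gamma-s\le L\rho$ by (i). Given $\delta>0$, let $A_p$ be the set of those points $\gamma(s)\in\bigcup G_i$ for which
\begin{itemize}
\item[(1)] $T_\gamma-s\ge\delta\rho$;
\item[(2)] $\theta(\gamma(s'))\ge\delta$ for at least half of the $s'\in[\frac14,\frac12]$.
\end{itemize}

Since $h_\gamma(s)/s^{N-1}$ is nonincreasing, we have $\int_{T_\gamma-\delta\rho}^{T_\gamma}h_\gamma\le C\delta\int_{T_\gamma-\rho}^{T_\gamma}h_\gamma$. So the part of $B_\rho(z_i)$ where (1) fails has measure at most $C\delta V_{3\rho}(z_i)$. Therefore (1) fails on a set of $\mu$-measure at most $C\delta M$.

For a fixed $x\in\bigcup G_i$, measure contraction towards $x$ shows that (2) fails only for a set of points $p$ of measure at most $C\meas(\{\theta<\delta\}\cap B_3(o))$. This tends to $0$ with $\delta$. By Fubini's theorem we can thus fix $\delta$, independently of $\rho$, and then $p$, so that $\mu(A_p)\ge M/(2L)$.

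A ray meets $A_p$ in a set of length at most $L\rho$. On this set, Proposition~\ref{prop:jac} together with (1) and (2) gives $J_\gamma\le C\rho^{n-1-\beta}\int_{1/4}^{1/2}h_\gamma$. By \eqref{eq:rays},
\[
\int_{A_p}\theta^{-1}\di\meas\le C\rho^{n-\beta}V_1(p),
\]
and \eqref{eq:mu} yields $M\le C\rho^{-\beta}$.
\end{proof}

\begin{theorem}[Covering estimate]\label{thm:cover}
Let $X$ be an $\RCD(K,N)$ space of essential dimension $n\ge1$, and let $\eps>0$ and $b>\beta(n,N)$. Then for all $o\in X$ and all dyadic $r$,
\begin{equation}\label{eq:cover}
\Cov\bigl(S_\eps(r)\cap B_1(o),r\bigr)\le C(K,N,\eps,b)\,r^{-b}.
\end{equation}
\end{theorem}
\begin{proof}
We may assume that $\eps$ is small. Fix $b'\in(\beta,b)$, so that $b'>n-1$.

Call a pointed space $(Y,y)$ \emph{thin} if $\Cov(S(t)\cap\bar B_1(y),t)\le C_Yt^{-b'}$ for some $C_Y\ge1$ and all dyadic $t$. Here $S(t)$ always refers to $\R^n$.

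Call a ball $B_\rho(z)$ of dyadic radius \emph{$\eta$-contracting} if there are balls $B_{\rho_i}(z_i)$, with dyadic radii $\rho_i\le\rho/2$, such that
\[
\sum_i\rho_i^b\le\rho^b,\qquad S(r)\cap B_\rho(z)\subset\bigcup_{\rho_i\ge r}B_{\rho_i}(z_i)\quad\text{for all dyadic }r\le\eta\rho .
\]

\emph{Step 1. If $\mathcal Y$ is a compact family of thin spaces, there are $\eta\le\frac12$ and $\delta>0$ such that $B_\rho(z)$ is $\eta$-contracting whenever $\mathbb D(X_{z,\rho},\mathcal Y)<\delta$.}

By compactness it suffices to work near a single $Y\in\mathcal Y$. Rescale so that $\rho=1$ and fix a dyadic $\eta\le\frac12$. Non-flatness at a given scale is a closed condition. So if $X_{z,1}$ is close enough to $Y$, then $\Cov(S(t)\cap B_1(z),t)\le C_Yt^{-b'}$ for the finitely many dyadic $t\ge\eta$.

Let $x\in S(r)\cap B_1(z)$ with $r\le\eta$. Let $t_1\ge r$ be the largest dyadic scale $\le\eta$ with $x\in S(t_1)$. Let $t_0>\eta$ be the next larger dyadic scale with $x\in S(t_0)$, or $t_0=1$ if there is none. By Lemma~\ref{lem:exit}, the points with given $(t_0,t_1)$ are covered by $CC_Yt_0^{-b'}(t_0/t_1)^{n-1}$ balls of radius $t_1$. The sum of the $b$-th powers of all these radii is at most
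\[
CC_Y\sum_{t_1\le\eta<t_0}t_0^{n-1-b'}t_1^{b-n+1}\le CC_Y\eta^{b-b'},
\]
which is less than $1$ for small $\eta$.

\emph{Step 2. Let $F_\rho$ be the set of $z\in B_2(o)$ such that $B_\rho(z)$ is not $\eta$-contracting. If $\Cov(F_\rho,\rho)\le\Lambda\rho^{-\beta}$ for all dyadic $\rho$, then \eqref{eq:cover} holds with a constant depending also on $\Lambda$ and $\eta$.}

Fix $r$. Start with the ball $B_1(o)$ and, for each dyadic $\rho\ge2r$, with at most $C\Lambda\rho^{-\beta}$ balls of radius $\rho/2$ covering $\bigcup_{z\in F_\rho}B_\rho(z)$. Since $b>\beta$, the $b$-th powers of the radii have sum at most $C(1+\Lambda)$.

As long as there is a ball of radius $\rho\ge r/\eta$, we proceed as follows. If it is contracting, we replace it by those of its balls $B_{\rho_i}(z_i)$ which have $\rho_i\ge r$. Otherwise we delete it. The sum does not increase. So we end with at most $C(1+\Lambda)r^{-b}$ balls, of radii in $[r,r/\eta)$.

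These balls cover $S(r)\cap B_1(o)$. Indeed, given $x$ in this set, take a smallest ball occurring in the process and containing $x$. If its radius $\rho$ were at least $r/\eta$, then $x$ would lie either in one of its replacements or in an initial ball of radius $\rho/2$, a contradiction. The claim follows by doubling.

\emph{Step 3. If $K=0$, then \eqref{eq:cover} holds with a constant depending on $(X,o)$.}

We argue by induction on $n$, for all $N$, $\eps$ and $b$ at once. If $n=1$, then $X$ is a one-dimensional manifold with boundary and $\meas=h\Ha^1$, with $h^{1/(N-1)}$ locally concave \cite{KL}. For small $r$ the set $S(r)$ then lies within distance $Cr$ of the boundary, and the claim follows.

Let $n\ge2$. Let $\mathcal Y$ be the compact family of normalized pointed $\RCD(0,N)$ spaces of dimension at most $n$ which either have dimension less than $n$ or contain a line. We check that each $Y\in\mathcal Y$ is thin.

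Suppose that $Y$ has dimension $n'$ with $1\le n'<n$. Sort its points according to the smallest dyadic scale $t\ge r$ at which they are non-flat with respect to $\R^{n'}$ (with $t=1$ if there is none). The inductive hypothesis and \eqref{eq:vol} give, for any $\kappa>0$,
\[
\Cov(\bar B_1(y),r)\le C\sum_{t\ge r}t^{-\beta(n',N)-\kappa}(t/r)^{n'+\kappa}.
\]
This is $O(r^{-b'})$ for small $\kappa$, because $\max\{n',\beta(n',N)\}\le\beta(n,N)$.

Suppose instead that $Y$ has dimension $n$ and contains a line. Then $Y=\R\times Y'$, where $Y'$ is an $\RCD(0,N-1)$ space of dimension $n-1$ \cite{Gi1}. We have $S_\eps(t)\subset\R\times S^{Y'}_{\eps'}(t)$ for some $\eps'>0$. Moreover $1+\beta(n-1,N-1)\le\beta(n,N)$, because $\sqrt{k(k+N-n)}-k$ increases with $k$. So $Y$ is thin by the inductive hypothesis.

Take $\eta,\delta$ from Step 1. We claim that for some $L$ every ball $B_\rho(z)$ with $\mathbb D(X_{z,\rho},\mathcal Y)\ge\delta$ satisfies (i) and (ii) of Proposition~\ref{prop:ends}. If not, a sequence of counterexamples with $L\to\infty$ converges after rescaling to a space $(Y,y)\notin\mathcal Y$. Since $Y$ contains no line, (i) eventually holds. Since $Y$ has an $n$-regular point in $B_{1/2}(y)$, the rescaled balls eventually contain a flat ball of fixed radius, and (ii) follows from Lemma~\ref{lem:density}. This proves the claim. Now Proposition~\ref{prop:ends} provides the hypothesis of Step 2.

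\emph{Step 4. Conclusion.} By Step 3 and the argument above for lower dimensions, the compact family $\mathcal Y$ of \emph{all} normalized pointed $\RCD(0,N)$ spaces of dimension at most $n$ consists of thin spaces. Take $\eta,\delta$ from Step 1. By compactness there is $\rho_0=\rho_0(K,N,\delta)$ such that $\mathbb D(X_{z,\rho},\mathcal Y)<\delta$ for all $z$ and all $\rho\le\rho_0$. So $F_\rho$ is empty for $\rho\le\rho_0$, and Step 2 applies with uniform constants.
\end{proof}

\section{Weyl's law with remainder}

Let $X$ be compact, with diameter at most $D$ and essential dimension $n\ge1$. Let $H:=-\Delta$, and let $(\phi_i)$ be an orthonormal basis of real eigenfunctions with eigenvalues $\lambda_i$. We first show that a covering estimate implies a remainder estimate, with no restriction on $N$.

\begin{theorem}\label{thm:berry}
Let $n-1\le b<b'<n$. There is $\eps=\eps(K,N,b,b')>0$ with the following property. If $\Cov(S_\eps(r),r)\le Mr^{-b}$ for all dyadic $r$, then $\Ha^n(X)=\Ha^n(\Reg)<\infty$ and
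\[
\bigl|N_X(\lambda)-c_n\Ha^n(X)\lambda^{n/2}\bigr|\le C(K,N,D,M,b,b')\,\lambda^{b'/2}\qquad\forall\lambda\ge1.
\]
\end{theorem}

The proof needs three lemmas. Fix a small $\kappa>0$, and choose $\eps$ so that Lemmas~\ref{lem:density} and~\ref{lem:chain} apply. Let $\lambda=\omega^2$ be large and let $\rho$ be dyadic with $\frac12<\rho\omega\le1$. Put
\[
\nu:=\meas/V_\rho,\qquad\en(\phi):=|\nabla\phi|^2+\lambda\phi^2 .
\]
We write $A\lesssim B$ if $A\le C\omega^{C_0\kappa}B$, where $C$ depends on $K,N,D,M,b,\kappa$ and $C_0$ depends only on $N$. In particular $\log\omega\lesssim1$. The Gaussian bounds at time $1/\lambda$ give
\begin{equation}\label{eq:crude}
\sum_{\lambda_i\le9\lambda}\en(\phi_i)\le C\lambda/V_\rho\qquad\meas\text{-a.e.}
\end{equation}
We denote by $g$ the scalar product of the tangent module.

\begin{lemma}[Coordinates]\label{lem:coord}
There are functions $u_1,\dots,u_J\in D(\Delta)$, with $J\le C\log\omega$ and $|u_a|+|\nabla u_a|\le C$, with the following property. Put $\tau:=\rho^\kappa/4$ and $G:=\sum_a\mathrm du_a\otimes\mathrm du_a$, and let $\Sigma$ be the set where the inequality $G\ge\tau g$ fails. Then the function
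\[
h:=1+\omega1_\Sigma+\sum_a\bigl(|\Hess u_a|+|\Delta u_a|\bigr)
\]
satisfies
\begin{equation}\label{eq:h}
\int h\di\nu\lesssim\omega^{b+1},\qquad\int h^2\di\nu\lesssim\omega^{b+2}.
\end{equation}
\end{lemma}
\begin{proof}
For dyadic $t\in[\rho,1]$, let $X_t$ be the set of points $x$ for which $t$ is the smallest dyadic scale $\ge\rho$ with $x\in S(t)$. We put in $X_1$ also the points for which there is no such scale. A maximal $t/2$-separated subset $Z_t$ of $X_t$ has at most $Ct^{-b}$ elements.

For $t>\rho$ and $z\in Z_t$, take a chart $u^z$ at $(z,t/2)$. Take also a cut-off $\chi^z$ equal to $1$ on $B_{2t}(z)$ and supported in $B_{3t}(z)$. Split $Z_t$ into at most $C$ classes, in each of which the balls $B_{3t}(z)$ are disjoint. For each $t$ and each class, form the sum $\sum_z\chi^zu^z$. The $u_a$ are the components of these maps.

Let $u_a$ come from the scale $t_a$, and put $F:=|\Hess u_a|+|\Delta u_a|$. The support of $F$ is covered by $Ct_a^{-b}$ balls of radius $t_a$. By \eqref{eq:hess}, $\fint_{B_t(x)}F^2\di\meas\le Ct^{-2}$ for all $x$ and all $t\le t_a$. The function $F=1$ has the same two properties, with $t_a=1$.

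Put $X'_t:=X_t$ for $t<t_a$, and let $X'_{t_a}$ be the rest of the support of $F$. Each $X'_t$ is covered by $Ct^{-b}$ balls of radius $t$, and $V_t\lesssim(t\omega)^nV_\rho$ on $X'_t$ by \eqref{eq:vol}. Hence, for $j=1,2$,
\[
\int_{X'_t}F^j\di\nu\lesssim t^{-b}(t\omega)^nt^{-j}\le C\omega^{b+j},
\]
because $n-b-j\le0$ and $t\ge\rho$. We then sum over $t$ and $a$.

It remains to show that $\nu(\Sigma)\lesssim\omega^b$. Clearly $\nu(X_\rho)\le C\omega^b$. Let $x\in X_t$ with $t>\rho$, and choose $z\in Z_t$ with $\dist(x,z)<t/2$. On $B_{2\rho}(x)$ the components of $u^z$ are among the $u_a$. The tangent module has rank $n$, so $G\ge\tau g$ wherever $\Gamma(u^z)\ge\tau I$. By \eqref{eq:gram}, the mean of $\Gamma(u^z)$ on $B_\rho(x)$ is at least $2\tau I$. The Poincar\'e inequality therefore gives
\[
\meas(\Sigma\cap B_\rho(x))\le\frac{C\rho}{\tau}\int_{B_{2\rho}(x)}\sum_a|\Hess u_a|\di\meas .
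\]
Divide by $V_\rho(x)$ and sum over a maximal $\rho$-separated subset of $X\setminus X_\rho$.
\end{proof}

Consider a vector field $Y=\sum_aM_a\nabla u_a$ with $M_a\in H^{1,2}\cap L^\infty$, and write $Y\phi:=\langle Y,\nabla\phi\rangle$. For finite linear combinations $\phi,\psi$ of eigenfunctions, integration by parts gives the Rellich identity
\begin{equation}\label{eq:rellich}
\begin{split}
T_Y(\phi,\psi)&:=\int\bigl[(H\phi-\lambda\phi)\,Y\psi+(H\psi-\lambda\psi)\,Y\phi\bigr]\di\meas\\
&=\int\bigl[2\nabla^{s}Y(\nabla\phi,\nabla\psi)-\dv Y\,\bigl(\langle\nabla\phi,\nabla\psi\rangle-\lambda\phi\psi\bigr)\bigr]\di\meas,
\end{split}
\end{equation}
where $\nabla^sY$ is the symmetric part of $\nabla Y$.

For $1\le s\le2\omega$, let $E_s$ be the span of the $\phi_i$ with $|\sqrt{\lambda_i}-\omega|\le s$. On $E_s$ we consider the quadratic form $Q(\phi):=\lambda^{-1}\int h\,\en(\phi)\di\meas$.

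\begin{lemma}[Spectral windows]\label{lem:window}
The eigenvalues $q_j$ of $Q$ on $E_s$, with respect to the $L^2$ norm, satisfy
\[
\sum_j\min\{1,q_j/s\}\lesssim\omega^b .
\]
In particular $\dim E_1\lesssim\omega^b$.
\end{lemma}
\begin{proof}
Let $\phi\in E_s$, and put $f:=H\phi-\lambda\phi$ and $\en:=\en(\phi)$. Then $\|f\|_2\le Cs\omega\|\phi\|_2$ and $\int\en\di\meas\le C\lambda\|\phi\|_2^2$. Hence
\[
\mathcal F:=\int\bigl(h\en+|f|\en^{1/2}\bigr)\di\meas\le C\lambda\bigl(Q(\phi)+s\|\phi\|_2^2\bigr).
\]
We first claim that
\begin{equation}\label{eq:mora}
\int_{B_\rho(x)}\en\di\meas\lesssim\mathcal F/\omega\qquad\forall x\in X.
\end{equation}
Let $v:=(u_a-u_a(x))_a\in\R^J$ and $R\in[1/\omega,1]$, and set
\[
\Psi(v):=(R^2+|v|^2)^{(1+\kappa)/2},\qquad w:=(R^2+|v|^2)^{(\kappa-1)/2}\le\omega .
\]
Then $|D\Psi|\lesssim1$, $\kappa wI\le D^2\Psi\le2wI$ and $|D^3\Psi|+|Dw|\lesssim w/R$. The tensor $\Theta:=\sum_{a,c}\partial_a\partial_c\Psi(v)\,\mathrm du_a\otimes\mathrm du_c$ is nonnegative, and $\Theta\ge\kappa\tau wg$ outside $\Sigma$. The vector field $Y:=\nabla(\Psi(v))$ satisfies
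\[
|Y|\lesssim1,\qquad|\nabla Y-\Theta|+|\dv Y-\tr\Theta|\lesssim h .
\]
Let $\zeta$ be either $w$ or $\tr\Theta$. Then $|\zeta|\lesssim\omega$ and $|\nabla\zeta|\lesssim w/R+\omega h$, so that
\[
\Bigl|\int\zeta\bigl(|\nabla\phi|^2-\lambda\phi^2\bigr)\di\meas\Bigr|=\Bigl|\int\bigl(\zeta\phi f-\phi\langle\nabla\zeta,\nabla\phi\rangle\bigr)\di\meas\Bigr|\lesssim\mathcal F+\frac1{R\omega}\int w\en\di\meas .
\]
Using this with $\zeta=\tr\Theta$ in \eqref{eq:rellich}, we bound $\int\Theta(\nabla\phi,\nabla\phi)\di\meas$ by the same right hand side. Since $w1_\Sigma\le h$, the same bound holds for $\int w|\nabla\phi|^2\di\meas$. The case $\zeta=w$ now gives
\[
\int w\en\di\meas\lesssim\mathcal F+\frac1{R\omega}\int w\en\di\meas,
\]
with an implicit factor independent of $R$. Choose $R\omega$ equal to twice this factor, which is allowed for small $\kappa$ and large $\omega$. The last term is then absorbed. Moreover $R\omega\lesssim1$, so $w\gtrsim\omega$ on $B_\rho(x)$. This proves \eqref{eq:mora}.

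Now write $\phi=\phi'+\phi''$ with $\phi':=\exp(1-H/\lambda)\phi$. By the Bakry--\'Emery estimate and the Gaussian bound,
\[
V_\rho\,\en(\phi')\le C\sup_x\int_{B_\rho(x)}\en\di\meas .
\]
We have $\phi''\in E_s$ and $\|\phi''\|_2\le C(s/\omega)\|\phi\|_2$, so \eqref{eq:crude} gives $V_\rho\,\en(\phi'')\le Cs^2\|\phi\|_2^2$. Altogether,
\[
V_\rho\,\en(\phi)\lesssim\omega\bigl(Q(\phi)+s\|\phi\|_2^2\bigr)\qquad\meas\text{-a.e.}
\]
At almost every point, $\en$ is a quadratic form on $E_s$ of rank at most $n+1$. Its trace with respect to $Q+s\|\cdot\|_2^2$ is therefore at most $n+1$ times its norm. If $(\psi_j)$ is an orthonormal eigenbasis of $Q$, this means that
\[
\sum_j\frac{\en(\psi_j)}{q_j+s}\lesssim\frac{\omega}{V_\rho}.
\]
Multiplying by $h/\lambda$ and integrating, we obtain $\sum_jq_j/(q_j+s)\lesssim\omega^b$ from \eqref{eq:h}. The last assertion holds because $h\ge1$ implies $q_j\ge1$.
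\end{proof}

Put $A_Y\phi:=Y\phi+\frac12\phi\dv Y$. The matrix $Y_{ij}:=\int\phi_jA_Y\phi_i\di\meas$ is antisymmetric.

\begin{lemma}[Commutator estimate]\label{lem:comm}
If $|M_a|\lesssim1$ and $|\nabla M_a|\lesssim h$, then
\[
\sum_{\lambda_i\le\lambda<\lambda_j}Y_{ij}^2\lesssim\omega^{b+2}.
\]
\end{lemma}
\begin{proof}
We have $|Y|\lesssim1$ and $|\nabla Y|+|\dv Y|\lesssim h$. Put $T_{ij}:=T_Y(\phi_i,\phi_j)$ and $D_{ij}:=\int\phi_i\phi_j\dv Y\di\meas$. By the definition of $T_Y$,
\[
T_{ij}=(\lambda_j-\lambda_i)Y_{ij}-\tfrac12(\lambda_i+\lambda_j-2\lambda)D_{ij}.
\]
So for $\lambda_i\le\lambda<\lambda_j$ we get
\[
|Y_{ij}|\le\frac{|T_{ij}|}{\lambda_j-\lambda_i}+\frac{|D_{ij}|}2 .
\]
By \eqref{eq:crude} and \eqref{eq:h}, $\sum_{\lambda_i\le\lambda}\sum_jD_{ij}^2\lesssim\int h^2\di\nu\lesssim\omega^{b+2}$. We split the pairs $(i,j)$ into three groups.

\emph{Pairs with $\lambda_j>4\lambda$.} If $\psi$ is a combination of such $\phi_j$, the second line of \eqref{eq:rellich} gives $|T_Y(\phi_i,\psi)|\lesssim\|h\,\en(\phi_i)^{1/2}\|_2\|\nabla\psi\|_2$. By duality, $\sum_jT_{ij}^2/\lambda_j\lesssim\int h^2\en(\phi_i)\di\meas$. Since $(\lambda_j-\lambda_i)^2\ge c\lambda\lambda_j$, these pairs contribute $\lesssim\int h^2\di\nu\lesssim\omega^{b+2}$.

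\emph{Pairs with $\phi_i,\phi_j\in E_1$.} Here we use $Y_{ij}=\int\phi_jY\phi_i\di\meas+\frac12D_{ij}$ and $\|Y\phi_i\|_2\lesssim\omega$. The first term contributes $\lesssim\lambda\dim E_1\lesssim\omega^{b+2}$.

\emph{The remaining pairs.} Let $s\in[2,2\omega]$ be the least power of two such that $\phi_i,\phi_j\in E_s$. Then $\lambda_j-\lambda_i\ge s\omega/2$. For $\phi,\psi\in E_s$, the two lines of \eqref{eq:rellich} give respectively
\[
|T_Y(\phi,\psi)|\lesssim\lambda s\|\phi\|_2\|\psi\|_2,\qquad|T_Y(\phi,\psi)|\lesssim\lambda\sqrt{Q(\phi)Q(\psi)}.
\]
We compute the Hilbert--Schmidt norm of $T_Y$ on $E_s$ in an eigenbasis $(\psi_l)$ of $Q$. By the first bound, each row or column with $q_l>s$ has squared norm $\lesssim\lambda^2s^2$. In the remaining block, the second bound shows that the $l$-th row has squared norm $\lesssim\lambda^2sq_l$. By Lemma~\ref{lem:window}, the squared Hilbert--Schmidt norm is $\lesssim\lambda^2s^2\omega^b$. So each of the $O(\log\omega)$ values of $s$ contributes $\lesssim\omega^{b+2}$.
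\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:berry}]
Let $\Gamma$ be the $J\times J$ Gram matrix of the $u_a$, and let $\varphi(t):=1/\max\{t,\tau\}$. Set
\[
Y^a:=\sum_c\varphi(\Gamma)_{ac}\nabla u_c .
\]
On symmetric matrices, the map $\Gamma\mapsto\varphi(\Gamma)$ is $\tau^{-2}$-Lipschitz for the Hilbert--Schmidt norm. So Lemma~\ref{lem:comm} applies both to $Y^a$ and to $\nabla u_a$. Moreover $\sum_aY^a\otimes\nabla u_a=G\varphi(G)$. This tensor lies between $0$ and $g$, and it equals $g$ outside $\Sigma$.

Fix $a$, and write $u=u_a$, $Y=Y^a$ and $u_{ij}:=\int u\phi_i\phi_j\di\meas$. Integration by parts gives
\[
(\nabla u)_{ij}=\tfrac12(\lambda_i-\lambda_j)u_{ij},\qquad\int\langle Y,\nabla u\rangle\phi_i^2\di\meas=-2\sum_ju_{ij}Y_{ij}.
\]
We obtain the sum rule
\begin{equation}\label{eq:sum}
\sum_{\lambda_i\le\lambda}\int\bigl[(\lambda-\lambda_i)\langle Y,\nabla u\rangle\phi_i^2-2(A_{\nabla u}\phi_i)(A_Y\phi_i)\bigr]\di\meas=\sum_{\lambda_i\le\lambda}\sum_j(\lambda_i+\lambda_j-2\lambda)u_{ij}Y_{ij}.
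\end{equation}
On the right, the terms with $\lambda_j\le\lambda$ cancel by antisymmetry. Each other term is at most $2|(\nabla u)_{ij}Y_{ij}|$ in absolute value. By Lemma~\ref{lem:comm}, the right hand side is $\lesssim\omega^{b+2}$ in absolute value.

Now sum \eqref{eq:sum} over $a$. The $i$-th integrand on the left differs from $n(\lambda-\lambda_i)\phi_i^2-2|\nabla\phi_i|^2$ by $\lesssim(h/\omega+h^2/\lambda)\,\en(\phi_i)$. By \eqref{eq:crude} and \eqref{eq:h}, the total error is $\lesssim\omega^{b+2}$. Let $P(\lambda):=\sum_i(\lambda-\lambda_i)_+$, so that $P'=N_X$ almost everywhere. Choosing $\kappa$ so small that $b+C_0\kappa\le b'$, we have proved that
\begin{equation}\label{eq:ode}
\bigl|(n+2)P(\lambda)-2\lambda N_X(\lambda)\bigr|\le C\lambda^{1+b'/2}
\end{equation}
for large $\lambda$. Thus the derivative of $\lambda^{-1-n/2}P(\lambda)$ is $O(\lambda^{-1-(n-b')/2})$. Integrating and using \eqref{eq:ode} again, we find $\ell\in[0,\infty)$ such that
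\[
|N_X(\lambda)-\ell\lambda^{n/2}|\le C\lambda^{b'/2}
\]
for large $\lambda$. By \eqref{eq:crude}, $N_X$ is uniformly bounded on bounded intervals. Hence $\ell\le C$, and the estimate extends to all $\lambda\ge1$.

It remains to identify $\ell$. By \cite[Theorem 4.2]{AHT} we have $c_n\Ha^n(\Reg)\le\ell$, so $\theta^{-1}\in L^1(\meas)$. For dyadic $r$ and $x\notin S(r)$, Lemma~\ref{lem:density} gives
\begin{equation}\label{eq:dom}
\frac{r^n}{V_r(x)}\le C\fint_{B_r(x)}\theta^{-1}\di\meas .
\end{equation}
The right hand side converges in $L^1(\meas)$ as $r\to0$. On the other hand, $\int_{S(r)}r^n/V_r\di\meas\le Cr^{n-b}\to0$. So the functions $r^n/V_r$ are uniformly integrable; by doubling, this remains true for non-dyadic $r$. Thus \eqref{eq:AHTcrit} holds, and $\ell=c_n\Ha^n(\Reg)$ by \eqref{eq:AHTlaw}.

Finally, since $b<n$, $\Ha^n$-almost every $x$ lies outside $S(r)$ for all small dyadic $r$. At such a point, \eqref{eq:dom} says that the finite measure $\Ha^n|_{\Reg}$ has positive upper $n$-density. This happens at $\Ha^n$-almost no point outside $\Reg$ (see \cite[Proposition 2.3]{AHT}). Hence $\Ha^n(X\setminus\Reg)=0$.
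\end{proof}

We can now prove our main result.

\begin{theorem}[Weyl's law with remainder]\label{thm:main}
Let $(X,\dist,\meas)$ be a compact $\RCD(K,N)$ space with diameter at most $D$ and essential dimension $n\ge1$. Assume that $(n-1)(N-n-4)<4$. Then $\Ha^n(X)=\Ha^n(\Reg)<\infty$ and, for every $b>\beta(n,N)$,
\[
\bigl|N_X(\lambda)-c_n\Ha^n(X)\lambda^{n/2}\bigr|\le C(K,N,D,b)\,\lambda^{b/2}\qquad\forall\lambda\ge1 .
\]
\end{theorem}
\begin{proof}
Since $\beta<n$, we may assume that $b<n$. Apply Theorem~\ref{thm:cover} with an exponent in $(\beta,b)$, and then Theorem~\ref{thm:berry}.
\end{proof}

For the lower bound we use higher dimensional versions of the Grushin spaces of \cite{PW,DHPW}. Instead of computing a second term, we compare two measures on the same metric space.

\begin{example}[Grushin cylinders]\label{ex:grushin}
Let $k:=n-1\ge1$ and $0<\alpha<1/k$. Assume that some $a$ satisfies
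\begin{equation}\label{eq:param}
a>1+k\alpha,\qquad a-\frac{a^2}{N-n}>k\alpha(1+\alpha).
\end{equation}
We construct a compact $\RCD(K,N)$ space of essential dimension $n$ whose remainder is not $o(\lambda^{k(1+\alpha)/2})$.

Let $f$ be smooth and nondecreasing on $(0,1]$, equal to $y$ on $(0,\frac12]$, and constant near $1$. On $(0,1]\times\mathbb T^k$ consider
\[
g=\mathrm dy^2+f(y)^{-2\alpha}\mathrm dx^2,\qquad\meas=f^a\,\mathrm{vol}_g=f^\sigma\,\mathrm dy\,\mathrm dx,\qquad\sigma:=a-k\alpha>1 .
\]
For $y\le\frac12$, the eigenvalues of the $N$-Bakry--\'Emery tensor are
\[
y^{-2}\Bigl(a-\frac{a^2}{N-n}-k\alpha(1+\alpha)\Bigr)\qquad\text{and}\qquad y^{-2}\alpha(\sigma-1),
\]
and both are positive. The regions $\{y\ge\delta\}$ have convex boundary, so they are $\RCD(K,N)$ spaces with $K$ independent of $\delta$ \cite{Han2}. The map $(y,x)\mapsto(\max\{y,\delta\},x)$ is $1$-Lipschitz and moves points by at most $\delta$. Hence these regions converge to the metric completion $X$, which is a compact $\RCD(K,N)$ space of essential dimension $n$.

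Since \eqref{eq:param} is an open condition, it also holds for some $a'>a$. This gives a second space $X'$, with the same distance and with $\sigma'>\sigma$. As $\sigma'>1$, the set $\{y=0\}$ has zero capacity in $X'$, and the smooth functions vanishing near it form a core. Multiplication by $f^{\sigma/2}$, respectively $f^{\sigma'/2}$, carries the two energies on such functions to forms $\mathcal E$, $\mathcal E'$ on $L^2(\mathrm dy\,\mathrm dx)$. They differ only in the potential, which equals $\sigma(\sigma-2)/(4y^2)$, respectively $\sigma'(\sigma'-2)/(4y^2)$, for $y\le\frac12$. Consequently, on the whole domain of $\mathcal E'$,
\[
\mathcal E(\psi)\le\mathcal E'(\psi)-\int(cy^{-2}-C)\psi^2\di y\di x .
\]
Let $Z,Z'$ be the heat traces and let $p'_t$ be the heat kernel of $X'$. If $(\psi_i)$ is an orthonormal eigenbasis of $\mathcal E'$, then $Z(t)\ge\sum_ie^{-t\mathcal E(\psi_i)}$ by Jensen's inequality. Since $e^s\ge1+s$, we get
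\[
Z(t)-Z'(t)\ge t\int(cy^{-2}-C)\,p'_t(\xi,\xi)\di\meas'(\xi).
\]
The strip $\{\sqrt t<y<2\sqrt t\}$ contains at least $ct^{-k(1+\alpha)/2}$ disjoint balls of radius $\sqrt t/4$. By the Gaussian lower bound, the integral of $p'_t(\xi,\xi)$ over each of them is at least $c$. Hence
\[
Z(t)-Z'(t)\ge ct^{-k(1+\alpha)/2}-CtZ'(t).
\]
Suppose that both remainders were $o(\lambda^{k(1+\alpha)/2})$. The two Weyl terms coincide, so both $Z-Z'$ and $tZ'=O(t^{1-n/2})$ would be $o(t^{-k(1+\alpha)/2})$. This is a contradiction, so one of $X$, $X'$ has the required property.
\end{example}

\begin{corollary}[Optimality of the exponent]\label{cor:sharp}
Let $n\ge2$ and $N_*(n)\le N<n+4+\frac4{n-1}$, and let $K<0$. For every $b<\beta(n,N)$ there is a compact $\RCD(K,N)$ space of essential dimension $n$ for which $N_X(\lambda)-c_n\Ha^n(X)\lambda^{n/2}$ is not $O(\lambda^{b/2})$.
\end{corollary}
\begin{proof}
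Write $\beta=k(1+\alpha_0)$, so that $4k\alpha_0(1+\alpha_0)=N-n$ and $\alpha_0<1/k$. Condition \eqref{eq:Nstar} is equivalent to $(N-n)/2\ge1+k\alpha_0$. So \eqref{eq:param} holds with $a=(N-n)/2$ for every $\alpha\in(0,\alpha_0)$. Choose $\alpha$ with $k(1+\alpha)>b$ in Example~\ref{ex:grushin}, and rescale the distance to adjust $K$.
\end{proof}

For $n+1<N<N_*(n)$, Example~\ref{ex:grushin} still shows that the optimal exponent is at least $k(1+\alpha)$ whenever $(1+k\alpha)^2<(N-n)(1-k\alpha^2)$. The round sphere shows that it is always at least $n-1$. In this range these lower bounds do not match $\beta$.

\section{Appendix: the density along geodesics}

We prove Proposition~\ref{prop:jac}. Throughout, $K=0$, $k:=n-1\ge1$ and $m:=N-n>0$. We use three known results.

The first is Han's inequality \cite{Han1}. For a test function $f$, put $\mathcal Df:=\Delta f-\tr\Hess f$. Then the measure $\mathbf\Gamma_2(f)$ satisfies
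\begin{equation}\label{eq:han}
\mathbf\Gamma_2(f)\ge\bigl(|\Hess f|^2+(\mathcal Df)^2/m\bigr)\meas .
\end{equation}

The second is Ren's identity \cite[Theorem 1.2]{Ren}. It states that $\log\theta\in L^2_{\rm loc}(\meas)$ and that, for test functions $f$ and compactly supported Lipschitz functions $\psi$,
\begin{equation}\label{eq:ren}
\int\log\theta\,\dv(\psi\nabla f)\di\meas=-\int\psi\,\mathcal Df\di\meas .
\end{equation}

The third concerns entropic interpolations \cite[Sections 4 and 5]{GT}. Let $\mu_0,\mu_1$ be probability measures with bounded densities and bounded supports. For $\eps\in(0,1)$ there is a curve $(\rho^\eps_t\meas)_{t\in[0,1]}$ joining them, with the following properties.
\begin{itemize}
\item For $t\in(0,1)$ we have $\partial_t\rho_t^\eps+\dv(\rho^\eps_t\nabla\vartheta^\eps_t)=0$, where $\rho^\eps_t$ and $\vartheta^\eps_t$ are locally test functions.
\item The quantities $\|\rho^\eps_t\|_\infty$ and $\int_0^1\!\int|\nabla\vartheta^\eps_t|^2\rho^\eps_t\di\meas\di t$ are uniformly bounded. As $\eps\to0$, the measures $\rho^\eps_t\meas$ converge to the $W_2$-geodesic from $\mu_0$ to $\mu_1$, in $W_2$ and with weak$^*$ convergence of the densities.
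\item The entropy $\mathcal S_\eps(t):=\int\rho^\eps_t\log\rho^\eps_t\di\meas$ belongs to $C([0,1])\cap C^2(0,1)$, and
\[
\mathcal S_\eps'=-\int\rho^\eps_t\Delta\vartheta^\eps_t\di\meas,\qquad\mathcal S_\eps''\ge\int\rho^\eps_t\di\mathbf\Gamma_2(\vartheta^\eps_t).
\]
\end{itemize}

\begin{lemma}\label{lem:entropy}
Let $(\mu_t)$ be a constant speed $W_2$-geodesic on an interval, with uniformly bounded densities and supports. Let $\mathcal S(t)$ be its entropy and let $\mathcal Z(t):=\int\log\theta\di\mu_t$. Then for all $A,B\in\R$, in the sense of distributions,
\[
\mathcal S''+2A\mathcal S'\ge2(B-A)\mathcal Z'-nA^2-mB^2 .
\]
\end{lemma}
\begin{proof}
Consider a compact subinterval. After an affine change of time, which rescales $A$ and $B$, it is $[0,1]$. Let $\chi:X\to[0,1]$ be Lipschitz, compactly supported, and equal to $1$ near the supports of the $\mu_t$. Put $B_\chi:=A+\chi(B-A)$. Since the tangent module has rank $n$,
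\[
|\Hess f|^2\ge2A\tr\Hess f-nA^2,\qquad(\mathcal Df)^2/m\ge2B_\chi\mathcal Df-mB_\chi^2 .
\]
So the density on the right of \eqref{eq:han} is at least $2A\Delta f+2(B-A)\chi\mathcal Df-nA^2-mB_\chi^2$.

By \eqref{eq:ren}, the function $\mathcal Z_\eps(t):=\int\chi\rho^\eps_t\log\theta\di\meas$ satisfies
\[
\mathcal Z_\eps'=\int\chi\rho^\eps_t\,\mathcal D\vartheta^\eps_t\di\meas+\int\rho^\eps_t\log\theta\,\langle\nabla\chi,\nabla\vartheta^\eps_t\rangle\di\meas .
\]
The last term tends to $0$ in $L^1(0,1)$, by the Cauchy--Schwarz inequality and weak$^*$ convergence. Also $\int(1-\chi)\rho^\eps_t\di\meas\to0$. Hence
\[
\mathcal S_\eps''+2A\mathcal S_\eps'\ge2(B-A)\mathcal Z_\eps'-nA^2-mB^2-e_\eps,\qquad\|e_\eps\|_{L^1(0,1)}\to0 .
\]
Define $U_\eps$ by $U_\eps(0)=0$ and
\[
U_\eps'+2AU_\eps=2(B-A)\mathcal Z_\eps-(nA^2+mB^2)t-\int_0^te_\eps .
\]
Define $U$ in the same way, with $\mathcal Z$ in place of $\mathcal Z_\eps$ and without the last term. Then $U_\eps\to U$ pointwise, and $\mathcal S_\eps-U_\eps$ is a convex function of $\xi(t):=\int_0^te^{-2As}\di s$.

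The entropy is lower semicontinuous, and $\mathcal S_\eps=\mathcal S$ at the endpoints. So $\mathcal S-U$, as a function of $\xi$, lies below its chord. The same is true on every subinterval, because changing the interval changes $U$ only by an affine function of $\xi$. Thus $\mathcal S-U$ is convex in $\xi$, which is the assertion.
\end{proof}

Along rays, the dimension $n$ improves to $n-1$. As in the usual self-improvement of the curvature-dimension condition, this comes from the freedom to choose the expansion in the radial direction.

\begin{proposition}[Riccati inequality]\label{prop:riccati}
For $q$-a.e.\ ray $\gamma$, the function $z:=\log\theta\circ\gamma$ has a locally absolutely continuous representative on $(0,T_\gamma)$. Moreover $y:=\log h_\gamma-z=\log J_\gamma$ satisfies, in the sense of measures,
\begin{equation}\label{eq:riccati}
-(y+z)''\ge\frac{(y')^2}{k}+\frac{(z')^2}{m}.
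\end{equation}
\end{proposition}
\begin{proof}
Put $w:=\log h_\gamma$, a concave function. Fix $A,B\in\R$ and $0<s_0<s_1$. Let $\mathcal Q$ be a set of rays, of positive measure, on which $T_\gamma>s_1$ and $w$ is uniformly bounded on $[s_0,s_1]$. Denote by $\bar w$ and $\bar z$ the averages over $\mathcal Q$.

Fix $t_0\in(s_0,s_1)$ and a small $\ell>0$. For $t$ near $t_0$, let $\mu_t$ be the image of the normalized measure $q|_{\mathcal Q}\otimes\mathcal L^1|_{[0,1]}$ under
\[
(\gamma,\sigma)\mapsto\gamma\bigl(t+\ell\sigma(1+A(t-t_0))\bigr).
\]
The function $\dist(p,\cdot)$ is $1$-Lipschitz, and it maps this transport to a monotone transport of the line with the same cost. So $(\mu_t)$ is a $W_2$-geodesic. Its densities are bounded by \eqref{eq:rays}.

As $\ell\to0$ we have $\mathcal Z\to\bar z$ in $L^1_{\rm loc}$ and, up to an additive constant, $\mathcal S(t)\to-\log(1+A(t-t_0))-\bar w(t)$. Put $\Lambda(t):=A/(1+A(t-t_0))$. Lemma~\ref{lem:entropy} gives, near $t_0$,
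\[
-\bar w''\ge2A(\bar w'-\bar z')+2B\bar z'-kA^2-mB^2-(\Lambda-A)^2 .
\]
The last term is continuous and vanishes at $t_0$, and $t_0$ is arbitrary. By a partition of unity, this term can be dropped. Since $\mathcal Q$ is arbitrary too, $q$-a.e.\ ray satisfies
\[
-w''\ge2A(w'-z')+2Bz'-kA^2-mB^2\qquad\text{for all rational }A,B.
\]
Taking $B-A=\pm1$, we see that $z'$ is a measure. Comparing singular parts and letting $B-A\to\pm\infty$, we see that it is absolutely continuous. We now optimize in $A$ and $B$ at almost every point. As the singular part of $-w''$ is nonnegative, \eqref{eq:riccati} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jac}]
Write $\beta=k(1+\alpha)$, so that $m=4k\alpha(1+\alpha)$, and put $\tau(t):=T_\gamma-t$. From \eqref{eq:riccati},
\[
-\tau w''\ge2\alpha y'-z'-\frac{k\alpha^2+m/4}{\tau}=2\alpha y'-z'-\frac{k\alpha(1+2\alpha)}{\tau}.
\]
On the other hand, $-\tau w''=-(\tau w')'-y'-z'$. The terms $z'$ cancel, and integration from $s'$ to $s$ gives
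\[
(1+2\alpha)\bigl(y(s)-y(s')\bigr)\le\tau(s')w'(s')-\tau(s)w'(s)+k\alpha(1+2\alpha)\log\frac{\tau(s')}{\tau(s)} .
\]
The concavity of $h_\gamma^{1/(N-1)}$ implies $-(N-1)/\tau(t)\le w'(t)\le(N-1)/t$. So the first two terms on the right are bounded above by a constant. Therefore $J_\gamma(s)\le C\tau(s)^{-k\alpha}J_\gamma(s')$, and $k\alpha=\beta-n+1$.
\end{proof}

\begin{thebibliography}{DHPW}
\small
\bibitem[AH]{AH} L. Ambrosio, S. Honda, Local spectral convergence in $\RCD^*(K,N)$ spaces, Nonlinear Anal. 177 (2018).
\bibitem[AHT]{AHT} L. Ambrosio, S. Honda, D. Tewodrose, Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces, Ann. Global Anal. Geom. 53 (2018); arXiv:1701.03906.
\bibitem[BPS]{BPS} E. Bru\`e, E. Pasqualetto, D. Semola, Rectifiability of $\RCD(K,N)$ spaces via $\delta$-splitting maps, Ann. Fenn. Math. 46 (2021).
\bibitem[BS]{BS} E. Bru\`e, D. Semola, Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows, Comm. Pure Appl. Math. 73 (2020).
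\bibitem[CL]{CL} E. C\'ardenas, L. Lafleche, Commutator estimates and quantitative local Weyl's law for Schr\"odinger operators with non-smooth potentials, arXiv:2501.01381.
\bibitem[CM]{CM} F. Cavalletti, A. Mondino, New formulas for the Laplacian of distance functions and applications, Anal. PDE 13 (2020).
\bibitem[CJN]{CJN} J. Cheeger, W. Jiang, A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).
\bibitem[DHPW]{DHPW} X. Dai, S. Honda, J. Pan, G. Wei, Singular Weyl's law with Ricci curvature bounded below, Trans. Amer. Math. Soc. Ser. B 10 (2023).
\bibitem[De]{De} Q. Deng, H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to non-branching, Geom. Topol. 29 (2025).
\bibitem[Di]{Di} Y. Ding, Heat kernels and Green's functions on limit spaces, Comm. Anal. Geom. 10 (2002).
\bibitem[FM]{FM} S. Fournais, S. Mikkelsen, An optimal semiclassical bound on certain commutators, arXiv:1912.08467.
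\bibitem[G1]{Gi1} N. Gigli, The splitting theorem in non-smooth context, arXiv:1302.5555.
\bibitem[G2]{Gi2} N. Gigli, Nonsmooth differential geometry, Mem. Amer. Math. Soc. 251 (2018).
\bibitem[GT]{GT} N. Gigli, L. Tamanini, Second order differentiation formula on $\RCD^*(K,N)$ spaces, J. Eur. Math. Soc. 23 (2021); arXiv:1802.02463.
\bibitem[H1]{Han1} B.-X. Han, Ricci tensor on $\RCD^*(K,N)$ spaces, J. Geom. Anal. 28 (2018).
\bibitem[H2]{Han2} B.-X. Han, Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds, Adv. Math. 373 (2020).
\bibitem[HS]{HS} E. M. Harrell, J. Stubbe, On trace identities and universal eigenvalue estimates for some partial differential operators, Trans. Amer. Math. Soc. 349 (1997).
\bibitem[Ho]{Ho} L. H\"ormander, The spectral function of an elliptic operator, Acta Math. 121 (1968).
\bibitem[IKY]{IKY} A. Iwahashi, Y. Kitabeppu, A. Yonekura, One dimensional RCD spaces always satisfy the regular Weyl's law, arXiv:2302.09494.
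\bibitem[Ji]{Ji} R. Jiang, Cheeger-harmonic functions in metric measure spaces revisited, J. Funct. Anal. 266 (2014).
\bibitem[JLZ]{JLZ} R. Jiang, H. Li, H. Zhang, Heat kernel bounds on metric measure spaces and some applications, Potential Anal. 44 (2016).
\bibitem[Ki]{Ki} Y. Kitabeppu, A sufficient condition to a regular set being of positive measure on RCD spaces, Potential Anal. 51 (2019).
\bibitem[KL]{KL} Y. Kitabeppu, S. Lakzian, Characterization of low dimensional $\RCD^*(K,N)$ spaces, Anal. Geom. Metr. Spaces 4 (2016).
\bibitem[La]{La} M. L. Lapidus, Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the Weyl--Berry conjecture, Trans. Amer. Math. Soc. 325 (1991).
\bibitem[Li]{Li} P. Li, On the Sobolev constant and the $p$-spectrum of a compact Riemannian manifold, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).
\bibitem[MN]{MN} A. Mondino, A. Naber, Structure theory of metric measure spaces with lower Ricci curvature bounds, J. Eur. Math. Soc. 21 (2019).
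\bibitem[NPZ]{NPZ} D. Navarro, J. Pan, X. Zhu, Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12, arXiv:2606.27724.
\bibitem[PW]{PW} J. Pan, G. Wei, Examples of Ricci limit spaces with non-integer Hausdorff dimension, Geom. Funct. Anal. 32 (2022).
\bibitem[PV]{PV} B. Perthame, L. Vega, Morrey--Campanato estimates for Helmholtz equations, J. Funct. Anal. 164 (1999).
\bibitem[Re]{Ren} T. Ren, The regular set of Ricci limit spaces, arXiv:2610.41449.
\bibitem[ZZ]{ZZ} H.-C. Zhang, X.-P. Zhu, Weyl's law on $\RCD^*(K,N)$ metric measure spaces, Comm. Anal. Geom. 27 (2019).
\end{thebibliography}

\end{document}
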